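# Uniqueness and global attraction of steady swarms with Newtonian repulsion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the aggregation equation with Newtonian repulsion. On $\mathbb R^n$, $n\ge2$, we prove that for every radial, strictly subharmonic attraction that dominates at long range there is exactly one steady state up to translation. It is radial, and it is the unique energy minimizer. This covers every power $|x|^q/q$ with $q>2-n$. For $q\ge0$ we deduce the global attractor conjecture of Fetecau, Huang and Kolokolnikov. On hyperbolic space we prove the corresponding results for attractions with constant or decreasing Laplacian, which settles a conjecture of Fetecau and Zhang. The main tool is a new sharp virial inequality, obtained from Hele-Shaw flow and the complex Monge–Ampère operator.

## 1. Introduction

Let $M=\mathbb R^n$ or $\mathbb H^n$, $n\ge2$. For a radial kernel $k$ write $k*\rho(x)=\int k(d(x,y))\rho(y)\,dy$. We study

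$$\partial_t\rho=\operatorname{div}(\rho\,\nabla K*\rho),\qquad E[\rho]=\frac12\iint K(d(x,y))\,d\rho(x)\,d\rho(y). \tag{1.1}$$

Here $K=G+A$, where $G$ is the fundamental solution of $-\Delta$ and $A$ is a radial attraction. With $F=\Delta A$ we have

$$\Delta K=F-\delta,\qquad K'(r)=\frac{m(r)-1}{|\partial B_r|},\qquad m(r)=\int_{B_r}F. \tag{1.2}$$

The standard Euclidean example is the *power law* $A=r^q/q$ with $q>2-n$ (and $A=\log r$ if $q=0$). Then $F=(q+n-2)r^{q-2}$.

### Previous results

For power laws, Fetecau, Huang and Kolokolnikov [FHK] ($q\ge2$) and Fetecau and Huang [FH] ($q>2-n$) showed that there is a unique steady state among those supported on a ball. On numerical evidence they conjectured that it is a global attractor. To my knowledge, the best results that do not assume the shape of the support are the following.

* For $q=2$ the attraction reduces to an external field. Convergence follows from Bertozzi, Laurent and Léger [BLL].
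* For $2\le q\le4$ the energy is convex at fixed centre of mass. This gives uniqueness of the minimizer (Lopes [Lo]) and symmetry of local minimizers (Carrillo and Shu [CS]). Shu [Sh] extended uniqueness of the minimizer slightly beyond this interval.
* Shu and Tadmor [ShT] proved uniqueness of steady states when $F$ is uniformly close to a positive constant.

On hyperbolic space, Fetecau and Zhang [FZ] conjectured that the uniform ball is the global attractor when $F$ is constant. Fetecau and Park [FP] proved symmetry of steady states for monotone $F$, assuming that the support is a ball. They also found the minimizer for $F=\cosh r$ by convexity, but could not treat constant $F$.

### New results

We assume one of the following.

**(E)** $M=\mathbb R^n$, $F$ is positive and continuous on $(0,\infty)$, $m(1)<\infty$, and $m(\infty)>1$.

**(H)** $M=\mathbb H^n$ and $F(r)=\Phi(\cosh r)$, where $\Phi\in C^1[1,\infty)$, $\inf\Phi>0$, and either $\Phi'\equiv0$ or $\Phi'<0$.

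By (1.2), $m(\infty)>1$ says exactly that $K$ is attractive at large distances. Hypothesis (E) involves no convexity, monotonicity or smallness condition.

Call $K$ *tame* if $F$ and $K'$ are bounded on $[1,\infty)$. This holds under (H), and for power laws with $q\le1$.

A *steady state* is a bounded probability density with $\rho\,\nabla K*\rho=0$ a.e. If $K$ is not tame we also require compact support. Nothing else is assumed about the support.

A *solution* is a weak solution of (1.1), consisting of probability densities, that is bounded and compactly supported on $[0,T]\times M$ for each $T$. For power laws, global existence for compactly supported Hölder data is proved in [FHK, FH].

**Theorem 1.** *Assume (E) or (H). Up to isometries there is exactly one steady state $\rho_*$. It is radial and satisfies $\rho_*=1_{B_R}\,F*\rho_*$ for some $R<\infty$. Up to isometries it is also the unique minimizer of $E$ among all probability measures.*

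For $F\equiv c$, the state $\rho_*$ is the uniform density on a ball of volume $1/c$.

**Theorem 2.** *Assume (E) or (H), and let $\rho(t)$ be a solution.*

*(a) For power laws with $q>1$, $\rho(t)$ converges in $L^1$ to the translate of $\rho_*$ with the same centre of mass.*

*(b) If $K$ is tame and $K(r)\to\infty$ as $r\to\infty$, then*
$$\inf_{\tau\in\operatorname{Isom}(M)}\|\rho(t)-\rho_*\circ\tau\|_{L^1}\longrightarrow0. \tag{1.3}$$
*This covers (H), and the power laws with $0\le q\le1$.*

*(c) More generally, (1.3) holds if the supports of $\rho(t)$ have bounded diameter, or if $K$ is tame and $\{\rho(t)\}$ is tight modulo isometries.*

One part of the conjecture of [FH] remains open. For $n\ge3$ and $2-n<q<0$, Theorem 1 applies, but I prove convergence only under the tightness assumption in (c).

The Euclidean results rest on the following inequality.

**Theorem 3 (sharp virial inequality).** *Let $F>0$ be radial and locally integrable on $\mathbb R^n$, $n\ge2$. Let $\rho\in L^1\cap L^\infty$ be nonzero, with $0\le\rho\le F*\rho$ a.e. Then*
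$$\iint\frac{m(|x-y|)}{|x-y|^{n-2}}\,\rho(x)\rho(y)\,dx\,dy\ \ge\ \iint\frac{\rho(x)\rho(y)}{|x-y|^{n-2}}\,dx\,dy. \tag{1.4}$$
*If equality holds, then $\rho$ is radial about some point.*

Steady states give equality in (1.4), so they are radial. Deducing symmetry from a Pohozaev-type identity and a sharp inequality is a familiar strategy; see [GPSY] for vortex patches. What is new here is the inequality. We prove it by slicing $\rho$ along two-dimensional planes, decomposing each slice by Hele-Shaw flow, and computing a Monge–Ampère mass in $\mathbb C^2$.

Hyperbolic space has no dilations. There we use a moving plane argument that needs no regularity of the free boundary.

## 2. The radial steady state

Let $\rho$ be a bounded probability density, compactly supported unless $K$ is tame. Then $f:=F*\rho$ is positive and continuous. Moreover $\nabla K*\rho=\nabla\Lambda$, where $\Delta\Lambda=f-\rho$ and $\Lambda\in W^{2,p}_{\rm loc}$ for all $p<\infty$. When the support is compact we take $\Lambda=K*\rho$.

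If $\rho$ is steady, the closed set $Z=\{\nabla\Lambda=0\}$ contains $\operatorname{supp}\rho$. Since $\nabla^2\Lambda=0$ a.e. on $Z$,

$$\rho=f\,1_Z,\qquad \Delta\Lambda=f\,1_{M\setminus Z}\ge0\qquad\text{a.e.} \tag{2.1}$$

**Lemma 2.1.** *If $\rho\in L^1$ has compact support and $0\le\rho\le F*\rho$, then $\rho$ is bounded.*

*Proof.* Choose $r_0$ with $m(r_0)\le1/2$, and let $T$ be convolution with $F1_{\{r<r_0\}}$. Then $\rho\le T\rho+C$. Iterating gives $\rho\le T^k\rho+2C$, and $T^k\rho\to0$ in $L^1$. ∎

The next construction follows the eigenvalue approach of [FHK, FH].

**Proposition 2.2.** *Assume (E) or (H). There is exactly one steady state $\rho_*$ that is radial about a given point. It satisfies $\rho_*=1_{B_R}F*\rho_*$ with $R<\infty$. Its potential is constant on $B_R$ and strictly increasing in the radius outside $B_R$.*

*Proof.* The operator $T_R\phi=1_{B_R}F*\phi$ on $L^2(B_R)$ is compact and self-adjoint, with positive kernel. Its norm is continuous in $R$ and at most $m(2R)$, so it tends to $0$ as $R\to0$. Testing with $1_{B_R}$ shows that the norm exceeds $1$ for large $R$: the Rayleigh quotient tends to $m(\infty)$ under (E), and is at least $|B_R|\inf F$ under (H).

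Choose $R$ with $\|T_R\|=1$. By the Perron–Frobenius theorem, $1$ is a simple eigenvalue with a positive eigenfunction $\rho_*$, which we normalize to mass one. It is radial by simplicity and bounded by Lemma 2.1. Its potential is radial and harmonic in $B_R$, hence constant there. So $\rho_*$ is steady.

For any radial steady state, (2.1) gives
$$|\partial B_r|\,\Lambda'(r)=\int_{B_r\setminus Z}f.$$
Thus $\Lambda'(r)=0$ forces $B_r\subset Z$, so $Z$ is a closed ball or all of $M$. In the latter case, integrating $\rho=F*\rho$ gives $m(\infty)=1$, which is excluded. The formula also gives $\Lambda'>0$ outside $Z$.

Let $\rho_1,\rho_2$ be two such states, with radii $R_1\le R_2$. Then
$$\int\rho_1\rho_2=\int\rho_1\,F*\rho_2=\int\rho_2\,F*\rho_1=\int\rho_1\rho_2+\int_{B_{R_2}\setminus B_{R_1}}\rho_2\,F*\rho_1 .$$
Hence $R_1=R_2$. If $\phi=\rho_1-\rho_2$ were nonzero it would take both signs, so $|\phi|=|F*\phi|<F*|\phi|$ on the ball. Integrating against $\rho_1$ would give $\int|\phi|\rho_1<\int|\phi|\rho_1$. ∎

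## 3. A planar inequality

Identify $\mathbb R^2$ with $\mathbb C$, and let $\nu_L$ be the uniform probability measure on $\{|z|=L\}$.

### 3.1 A three-term inequality

Normalize $dd^c$ by $dd^c\log|z|=\delta_0$. For continuous plurisubharmonic functions $\varphi_1,\varphi_2$ on $\mathbb C^2$, Bedford–Taylor theory defines a positive measure $dd^c\varphi_1\wedge dd^c\varphi_2$. We use three standard properties [BT], [Kl, Ch. 3 and §5.6].

1. The construction is local, and it commutes with complex linear changes of coordinates.
2. If $\varphi_1=g_1(z)$ and $\varphi_2=g_2(w)$, the measure is $\frac{\Delta g_1}{2\pi}\otimes\frac{\Delta g_2}{2\pi}$.
3. If both functions equal $\log(1+|z|+|w|)+O(1)$, the total mass is $1$.

Property 3 is usually stated for $\varphi_1=\varphi_2$. The mixed case follows by applying it to $\varphi_1$, $\varphi_2$ and $(\varphi_1+\varphi_2)/2$.

Call a pair $(\omega,S)$ *admissible* if $S\subset\mathbb C$ is compact and there is a continuous subharmonic $g\ge0$ on $\mathbb C$ with
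$$g=\log|z|+O(1)\ \text{ at }\infty,\qquad \omega=\frac{\Delta g}{2\pi},\qquad g|_S=0,\qquad \omega(\{g=0\})=0.$$
Then $\omega$ is a probability measure.

**Lemma 3.1.** *If $(\omega_1,S_1)$ and $(\omega_2,S_2)$ are admissible, then for every $L>0$*
$$(\omega_1\otimes\omega_2)\{|z-w|>L\}\ \ge\ (\nu_L*\omega_2)(S_1)+(\nu_L*\omega_1)(S_2). \tag{3.1}$$

*Proof.* For $\varepsilon>0$ put
$$\ell=\varepsilon+\log^+\frac{|z-w|}{L},\qquad \varphi_1=\max(g_1(z),\ell),\qquad \varphi_2=\max(g_2(w),\ell).$$
Both $\varphi_i$ are continuous, plurisubharmonic, and equal to $\log(1+|z|+|w|)+O(1)$. So $\Theta=dd^c\varphi_1\wedge dd^c\varphi_2$ is a probability measure. We evaluate it on three disjoint open sets.

On $\{g_1>\ell,\ g_2>\ell\}$ we have $\Theta=\omega_1\otimes\omega_2$. This set therefore has mass at least
$$(\omega_1\otimes\omega_2)\{|z-w|\le L,\ g_1(z)>\varepsilon,\ g_2(w)>\varepsilon\}.$$

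On $\{g_1<\ell<g_2\}$ we have $\Theta=dd^c\ell\wedge dd^cg_2$. In the coordinates $(\zeta,w)=(z-w,w)$ this is $\nu_L\otimes\omega_2$. Since $\ell=\varepsilon$ on $\{|\zeta|=L\}$, this set has mass at least
$$(\nu_L\otimes\omega_2)\{w+\zeta\in S_1,\ g_2(w)>\varepsilon\}.$$

The set $\{g_2<\ell<g_1\}$ is symmetric. The three masses sum to at most $1$. Let $\varepsilon\to0$ and use $\omega_i(\{g_i=0\})=0$. ∎

In the limiting case of two concentric discs with uniform measures on their boundaries, (3.1) is an equality. It says that the angles of a triangle sum to $\pi$.

### 3.2 Decomposition of a density

We use the weak Hele-Shaw flow in the external field generated by the density itself. The resulting decomposition is of Buyarov–Rakhmanov type [BR, HM].

Let $0\le\rho\in L^1\cap L^\infty(\mathbb C)$ have mass $N>0$, and set
$$U(z)=\int\log\frac{|z-w|}{1+|w|}\,\rho(w)\,dw .$$
Then $\Delta U=2\pi\rho$, and $U\in W^{2,p}_{\rm loc}$ for all $p<\infty$.

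We also have $\liminf_{z\to\infty}U(z)/\log|z|\ge N$. Indeed, $1+|w|\le(1+|z|)(1+|z-w|)$, so a tail of $\rho$ of mass $\varepsilon$ contributes at least $-C-\varepsilon\log(1+|z|)$. The remaining compactly supported part contributes $(N-\varepsilon)\log|z|+O(1)$.

For $0<t<N$ define
$$P_t=\sup\{u\ \text{subharmonic}:\ u\le U,\ \ u\le t\log|z|+O(1)\text{ at }\infty\},\qquad S_t=\{P_t=U\}.$$
The field $U/t$ is continuous, and $U/t-\log|z|\to\infty$. So the theory of weighted equilibrium measures applies [SaT, §§I.1, I.4]. It shows that $P_t$ is continuous, subharmonic, harmonic off $S_t$, and equal to $t\log|z|+O(1)$ at infinity. The sets $S_t$ are compact, and both $P_t$ and $S_t$ increase with $t$.

The function $U-P_t\ge0$ is subharmonic where it is positive, hence everywhere. Thus $0\le\Delta P_t\le2\pi\rho$, so $P_t\in W^{2,p}_{\rm loc}$. Consequently $\Delta P_t=\Delta U$ a.e. on $S_t$, and
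$$\Delta P_t=2\pi\rho1_{S_t},\qquad \int_{S_t}\rho=t .$$
Define
$$\Psi_\rho=\int_0^N1_{S_t}\,dt,\qquad\text{so that}\qquad \int\Psi_\rho\,\rho=\frac{N^2}{2}. \tag{3.2}$$
For $\rho=0$ put $\Psi_\rho=0$.

For small $h>0$ let $\omega_t^h=h^{-1}\rho1_{S_{t+h}\setminus S_t}$. The pair $(\omega_t^h,S_t)$ is admissible, with $g=(P_{t+h}-P_t)/h$. The last condition of admissibility holds because $g\in W^{2,p}_{\rm loc}$, so that $\Delta g=0$ a.e. on $\{g=0\}$.

The map $z\mapsto\inf\{t:z\in S_t\}$ pushes $\rho$ forward to Lebesgue measure on $(0,N)$. Disintegration gives compactly supported probability measures $\omega_t$ with
$$\rho=\int_0^N\omega_t\,dt,\qquad \omega_t^h=\frac1h\int_t^{t+h}\omega_s\,ds .$$
By Lebesgue differentiation, $\omega_t^h\to\omega_t$ weakly as $h\downarrow0$ for a.e. $t$. The supports stay in a fixed compact set.

**Lemma 3.2.** *For a.e. $t$ and all $c\in\mathbb C$, we have $\pi\int|z-c|^2d\omega_t\ge|S_t|$. Equality forces $\omega_t$ to be uniform on a circle centred at $c$.*

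*Proof.* Write $|S_t|=\pi r^2$, with $r>0$. The function $g$ above equals $\int\log|\cdot-z|\,d\omega_t^h(z)-\gamma$ for a constant $\gamma$. Integrate $g=0$ against the equilibrium measure of $S_t$. Frostman's theorem gives $\gamma\ge\log\operatorname{cap}S_t$, and Pólya's area inequality gives $\operatorname{cap}S_t\ge r$ [Ra, Theorems 3.3.4 and 5.3.5].

Since $g\ge0$ and the logarithm is upper semicontinuous, letting $h\to0$ yields
$$\int\log|z-a|\,d\omega_t(z)\ge\log r\qquad\text{for all }a\in\mathbb C. \tag{3.3}$$
Jensen's inequality with $a=c$ proves the first claim, with equality only if $\omega_t$ is carried by $\{|z-c|=r\}$.

In that case the left side of (3.3) is harmonic for $|a-c|<r$ and has a minimum at $a=c$. So it is constant in that disc, and all nonconstant Fourier modes of $\omega_t$ vanish. ∎

**Proposition 3.3.** *Let $0\le\rho_1,\rho_2\in L^1\cap L^\infty(\mathbb C)$ be nonzero, and let $\phi:(0,\infty)\to(0,\infty)$ be measurable. Then*
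$$\iint\Big(2\pi\!\int_0^{|z-w|}\!\phi(L)L\,dL\Big)\rho_1(z)\rho_2(w)\,dz\,dw\ \ge \iint\phi(|z-w|)\big[\Psi_{\rho_1}(z)\rho_2(w)+\rho_1(z)\Psi_{\rho_2}(w)\big]dz\,dw. \tag{3.4}$$
*If both sides are finite and equal, then $\rho_1$ and $\rho_2$ are radial about a common point.*

*Proof.* Apply (3.1) to $(\omega^h_{1,s},S_{1,s})$ and $(\omega^h_{2,t},S_{2,t})$, and integrate in $L$ against a nonnegative function in $C_c(0,\infty)$. Each term becomes the integral of a continuous function against the measures involved, so we may let $h\to0$.

It follows that, for a.e. $(s,t)$, inequality (3.1) holds for $(\omega_{1,s},S_{1,s})$ and $(\omega_{2,t},S_{2,t})$ for a.e. $L$. Multiply by $2\pi L\phi(L)$ and integrate in $L,s,t$ to obtain (3.4).

Suppose both sides are finite and equal. Since $\phi>0$, (3.1) is an equality for a.e. $(s,t,L)$. Integrating this equality against $2\pi L\,dL$ gives
$$\pi\iint|z-w|^2\,d\omega_{1,s}\,d\omega_{2,t}=|S_{1,s}|+|S_{2,t}|.$$
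Let $c_{1,s}$ and $c_{2,t}$ be the barycentres. The left side equals
$$\pi\int|z-c_{1,s}|^2d\omega_{1,s}+\pi\int|w-c_{2,t}|^2d\omega_{2,t}+\pi|c_{1,s}-c_{2,t}|^2 .$$
By Lemma 3.2, for a.e. $(s,t)$ the two measures are uniform on circles with the same centre. That centre is then independent of $s$ and $t$, up to null sets. Integrating in $s$ and $t$ finishes the proof. ∎

**Lemma 3.4.** *If $\rho(z,p)\ge0$ is bounded and integrable on $\mathbb C\times\mathbb R^k$, then $\Psi_{\rho(\cdot,p)}(z)$ is jointly measurable.*

*Proof.* It suffices to show that the relation $z\in S_t(\rho)$ is closed in the following sense. Let $\rho_j\to\rho$ in $L^1(\mathbb C)$ with a uniform $L^\infty$ bound, let $t_j\to t\in(0,\int\rho)$, and let $z_j\to z$ with $z_j\in S_{t_j}(\rho_j)$. We claim that $z\in S_t(\rho)$.

The potentials satisfy $U_j\to U$ locally uniformly. The envelopes $P_j$ satisfy $P_j\le U_j$ and $P_j(z_j)=U_j(z_j)$. By the maximum principle, they also satisfy $P_j\le C+t_j\log^+|\cdot|$. So a subsequence converges in $L^1_{\rm loc}$ to a subharmonic $u\le U$ with $u\le C+t\log^+|\cdot|$. The sub-mean value inequality gives $u(z)\ge\lim P_j(z_j)=U(z)$. Hence $z\in S_t(\rho)$. ∎

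## 4. Symmetry in Euclidean space

**Proof of Theorem 3.** For $n=2$, apply Proposition 3.3 with $\rho_1=\rho_2=\rho$ and $\phi=F$. By (3.2),
$$\iint m(|x-y|)\rho(x)\rho(y)\ \ge\ 2\int\Psi_\rho\,F*\rho\ \ge\ 2\int\Psi_\rho\,\rho=\Big(\int\rho\Big)^2 .$$
Equality forces $\rho$ to be radial.

Now let $n\ge3$.

*Slicing.* Fix a two-dimensional subspace $\Pi$ and write $x=(z,p)$, $y=(w,p')$ in $\Pi\times\Pi^\perp$. Put
$$\rho_p=\rho(\cdot,p),\qquad N_\Pi(p)=\int\rho_p\,dz,\qquad \Psi(z,p)=\Psi_{\rho_p}(z).$$
Apply (3.4) to $\rho_p$ and $\rho_{p'}$ with $\phi(L)=F\big(\sqrt{L^2+|p-p'|^2}\big)$, and integrate in $p$ and $p'$. Using $F*\rho\ge\rho$ and (3.2), we get

$$I_\Pi:=\iint\Big(2\pi\int_{|p-p'|}^{|x-y|}F(s)\,s\,ds\Big)\rho(x)\rho(y)\,dx\,dy\ \ge\ 2\int\Psi\,F*\rho\ \ge\ \int N_\Pi^2\,dp. \tag{4.1}$$

*Averaging.* Choose $\Pi$ uniformly at random. By Archimedes' theorem, the uniform probability measure on $S^{n-1}$ projects to the uniform probability measure on the unit ball of $\mathbb R^{n-2}$. The volume of that ball is $\beta=|S^{n-1}|/2\pi$. So for $r=|x-y|$,
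$$\mathbb P(|p-p'|<s)=(s/r)^{n-2}\qquad(0<s\le r).$$
Since $2\pi\int_0^rF(s)s^{n-1}ds=m(r)/\beta$,
$$\mathbb E\,I_\Pi=\frac1\beta\iint m(r)\,r^{2-n}\rho(x)\rho(y). \tag{4.2}$$
On the other hand, Young's inequality gives
$$\int N_\Pi^2\ \ge\ \frac{1}{\beta\varepsilon^{n-2}}\iint1_{\{|p-p'|<\varepsilon\}}\,\rho(x)\rho(y).$$
Take expectations and let $\varepsilon\to0$:
$$\mathbb E\int N_\Pi^2\ \ge\ \frac1\beta\iint r^{2-n}\rho(x)\rho(y). \tag{4.3}$$
Together, (4.1)–(4.3) prove (1.4).

*Equality.* The right side of (1.4) is finite. If equality holds, then for a.e. $\Pi$ all terms of (4.1) are finite and equal. By Proposition 3.3, almost every pair of nonzero slices is radial about a common point. So $\rho$ is invariant under the rotations about some axis $c_\Pi+\Pi^\perp$.

The group of isometries preserving $\rho$ is compact, so it fixes a point $c$. This point lies on all these axes. The group is closed, so it contains the rotations about $c+\Pi^\perp$ for every $\Pi$. These generate all rotations about $c$. ∎

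**Corollary 4.1.** *Under (E), every steady state is radial about some point.*

*Proof.* By (2.1), $\rho\le F*\rho$. Let $X_k$ be the nearest-point projection onto $\overline{B_k}$. With $r=|x-y|$, put
$$\theta_k(x,y)=\frac{(X_k(x)-X_k(y))\cdot(x-y)}{r^2}\in[0,1].$$
Symmetrizing the identity $\int\rho\,X_k\cdot\nabla K*\rho=0$ and using (1.2) gives
$$\iint\theta_k\,m(r)\,r^{2-n}\rho(x)\rho(y)=\iint\theta_k\,r^{2-n}\rho(x)\rho(y).$$
The integrals converge absolutely, because $X_k$ is bounded and either $K$ is tame or $\rho$ has compact support. Since $\theta_k\to1$, Fatou's lemma gives the reverse of (1.4). So equality holds in Theorem 3. ∎

## 5. Symmetry in hyperbolic space

**Proposition 5.1.** *Under (H), every steady state is radial about some point.*

We apply moving planes to $\Lambda$, in the spirit of the exterior overdetermined problems in [Si]. The difficulty is that $Z$ is only a closed set. It may have infinitely many components, with a different value of $\Lambda$ on each.

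*Proof.* By (1.2), $K'(r)\to\kappa:=\Phi(\infty)/(n-1)>0$. For any fixed $x_0$, it follows that $\langle\nabla\Lambda(x),\nabla d(x,x_0)\rangle\to\kappa$ as $x\to\infty$. Indeed, the contribution of $B_1(x)$ tends to zero because $\rho\in L^1\cap L^\infty$, and dominated convergence applies to the rest. Thus $Z$ is compact.

Let $o$ be the unique minimum point of the strictly convex function $\int\cosh d(\cdot,y)\rho(y)\,dy$. Balls below are centred at $o$ unless stated otherwise. Fix $b$ with $Z\subset B_b$.

**Step 1. An open set of half-spaces.** We consider only open half-spaces $H$ whose boundary meets $B_{2b}$. Let $\sigma=\sigma_H$ be the reflection in $\partial H$. On $H$ put
$$\eta_H=\rho-\rho\circ\sigma,\qquad W_H=\Lambda\circ\sigma-\Lambda,\qquad h=\sinh d(\cdot,\partial H).$$
The function $\eta_H$ is supported in $B_{5b}$. For $x,y\in H$ and any radial kernel $k$,
$$\cosh d(\sigma x,y)=\cosh d(x,y)+2h(x)h(y),$$
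$$k*\rho(\sigma x)-k*\rho(x)=\int_H\big[k(d(\sigma x,y))-k(d(x,y))\big]\eta_H(y)\,dy .$$

Fix a sufficiently large ball $B\supset B_{5b}$, and let $y\in H\cap B_{5b}$. The mean value theorem in the variable $\cosh d$ gives the following two-sided bounds, uniformly in $H$:
$$K(d(\sigma x,y))-K(d(x,y))\asymp e^{-d(o,x)}h(x)h(y)\qquad(x\in H\setminus B),$$
$$F(d(x,y))-F(d(\sigma x,y))\asymp h(x)h(y)\qquad(x\in H\cap B).$$
If $F$ is constant, the second difference is zero instead. Hence, for a large constant $C$, every $H$ in the open set
$$\mathcal O=\Big\{H:\ \int_Hh\,\eta_H^+>C\int_Hh\,\eta_H^-\Big\}$$
satisfies
$$W_H\ge0\ \text{ on }H\setminus B,\qquad f\circ\sigma\le f\ \text{ on }H\cap B. \tag{5.1}$$
Note that $H\in\mathcal O$ whenever $\eta_H\ge0$ and $\eta_H\not\equiv0$.

Fix a unit-speed geodesic $\gamma$ with $\gamma(0)=o$. Let $H_a$ be the half-space that contains $\gamma((-\infty,a))$ and whose boundary is orthogonal to $\gamma$ at $\gamma(a)$. Since $Z\subset H_b$, we have $H_b\in\mathcal O$. Let $\mathcal O_0$ be the component of $\mathcal O$ containing $H_b$.

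**Step 2. We have $W_H\ge0$ for all $H\in\mathcal O_0$.** Put $w(H)=\min_{\overline H}W_H\le0$. By (5.1) and $\Lambda\in C^1$, this is a locally Lipschitz function on $\mathcal O$.

Suppose $w(H)<0$. The minimum points then form a compact subset of $H\cap B$. On $(H\cap B)\setminus Z$,
$$\Delta W_H\le f\circ\sigma-f\le0 .$$
If no minimum point lay in $Z$, the strong minimum principle would make this compact set open, which is impossible. So some minimum point $y$ lies in $Z$. At this point $\nabla W_H=0$ and $\nabla\Lambda=0$, so
$$\nabla\Lambda(\sigma_Hy)=0. \tag{5.2}$$
This cannot happen for $H_b$, because $Z\subset H_b$. Hence $w(H_b)=0$.

Now take a smooth path $H(s)$ in $\mathcal O_0$ starting at $H_b$. If $w(H(s))<0$, choose $y$ as above. By (5.2),
$$w(H(s'))\le W_{H(s')}(y)=w(H(s))+o(|s'-s|).$$
Thus the Lipschitz function $s\mapsto w(H(s))$ has derivative zero a.e. on the set where it is negative. It starts at $0$, so it vanishes identically.

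**Step 3. If $H_{a'}\in\mathcal O_0$ for all $a'\in[a,b]$, then $\eta_{H_a}\ge0$.** Let $x\in\operatorname{supp}\rho\setminus\overline{H_a}$. Then $x\in\partial H_c$ for some $c\in(a,b)$. Let $e$ be the outer unit normal to $H_c$ at $x$.

For each unit tangent vector $(x',e')$ near $(x,e)$, the half-space with outer normal $e'$ at $x'$ belongs to $\mathcal O_0$. Step 2 and (5.1) then give
$$\partial_{e'}\Lambda(x')\ge0,\qquad\partial_{e'}f(x')\le0 .$$
For a unit vector $e'\in T_xM$ near $e$, let $X$ be the Killing field of translation along the geodesic with initial velocity $e'$. Then $X\Lambda\ge0$ and $Xf\le0$ in a small ball $V$ about $x$, independent of $e'$.

Write $X\Lambda=\psi-\chi$, with $\psi=X(G*\rho)$ and $\chi=-X(A*\rho)$. Both functions are continuous. Since $X$ commutes with $\Delta$, the following hold in $V$:

* $\chi$ is subharmonic, because $\Delta\chi=-Xf$;
* $\psi\ge\chi$, with equality on $Z$;
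* $\psi$ is harmonic off $Z$.

So $\psi$ satisfies the local sub-mean value inequality at every point of $V$, and $-X\rho=\Delta\psi\ge0$ in the sense of distributions. Thus $\rho$ is nonincreasing along $X$ in $V$, and the backward flow of $X$ keeps $x$ in $\operatorname{supp}\rho$ for a short time.

Varying $e'$, we find that $Z$ contains an open cone
$$\Gamma=\{\exp_x(-se'):\ 0<s<s_0,\ e'\text{ near }e\}.$$
In particular $\Lambda=\Lambda(x)$ on $\Gamma$.

The set $D=\{\sigma_Hx:\ H\in\mathcal O_0,\ x\notin\overline H\}$ is open, because $\partial H$ is the perpendicular bisector of $x$ and $\sigma_Hx$. By Step 2, $\Lambda\le\Lambda(x)$ on $D$. The arc $\{\sigma_{H_{a'}}x:\ a\le a'<c\}$ lies in $D$, and it enters $\Gamma$ as $a'\uparrow c$. By (2.1), $\Lambda$ is subharmonic, so it is constant on the component of $D$ containing this arc. Therefore $\sigma_{H_a}x\in Z$.

With $\sigma=\sigma_{H_a}$, (2.1) and (5.1) now give $\rho(\sigma x)=f(\sigma x)\ge f(x)=\rho(x)$ for a.e. such $x$. This proves the claim.

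**Step 4. Conclusion.** Let $a_*$ be the infimum of those $a$ for which $H_{a'}\in\mathcal O_0$ for all $a'\in[a,b]$. For $a_*<a\le b$, Step 3 shows that $H_a$ carries at least half the mass. Hence $a_*\ge-b$, and $\eta_{H_{a_*}}\ge0$ by continuity in $L^1$.

If $\eta_{H_{a_*}}\not\equiv0$, then $H_{a_*}$ lies in the open set $\mathcal O$, which contradicts the definition of $a_*$. So the reflection in $\partial H_{a_*}$ preserves $\rho$. It then fixes $o$, so $a_*=0$. Since $\gamma$ was arbitrary, $\rho$ is radial about $o$. ∎

Proposition 2.2, Corollary 4.1 and Proposition 5.1 prove the statements of Theorem 1 about steady states.

## 6. Minimizers

To finish the proof of Theorem 1, we show that minimizers exist and that each is a steady state.

The kernel $K$ is bounded below, lower semicontinuous and locally integrable. A minimizer $\mu$, with $\Lambda=K*\mu$ and $\lambda=2E[\mu]$, satisfies the standard Euler–Lagrange conditions (see [BCLR]):
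$$\Lambda=\lambda\quad\mu\text{-a.e.},\qquad \Lambda\le\lambda\ \text{ on }\operatorname{supp}\mu,\qquad\Lambda\ge\lambda\ \text{ a.e. on }M. \tag{6.1}$$

**Existence and compact support.** Suppose first that $K(\infty)=\infty$. A probability measure with $2E[\mu]\le C$ has a point $x$ with $K*\mu(x)\le C$. Hence

$$\text{sets of bounded energy are tight modulo isometries.} \tag{6.2}$$

Lower semicontinuity then gives a minimizer. Every minimizer has compact support by (6.1), because $\Lambda\to\infty$ at infinity.

Otherwise $M=\mathbb R^n$, and $K$ is eventually strictly increasing with a finite limit. Proposition 2.2 gives $2E[\rho_*]<K(\infty)$. Under these conditions, [CCP, Theorem 1.4] states that a minimizer exists and that every minimizer has compact support.

**Minimizers are steady states.** Let $\chi_\varepsilon=1_{B_\varepsilon}/|B_\varepsilon|$ and $k_\varepsilon=G-\chi_\varepsilon*G$. The kernel $k_\varepsilon$ is nonnegative, radially decreasing and supported in $\overline{B_\varepsilon}$. Since $\Delta k_\varepsilon=\chi_\varepsilon-\delta$,
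$$\chi_\varepsilon*K-K=k_\varepsilon*F-k_\varepsilon .$$

Put $f=F*\mu\in L^1_{\rm loc}$. For $\mu$-a.e. $x$, (6.1) gives $\chi_\varepsilon*\Lambda(x)\ge\Lambda(x)$ for all $\varepsilon$. Also $k_\varepsilon*\mu(x)<\infty$, because $K\sim G$ near $0$. Hence $k_\varepsilon*\mu(x)\le k_\varepsilon*f(x)$, that is,
$$\int_0^\varepsilon|k_\varepsilon'(r)|\,\mu(B_r(x))\,dr\ \le\ \int_0^\varepsilon|k_\varepsilon'(r)|\Big(\int_{B_r(x)}f\Big)dr .$$
So there are arbitrarily small $r$ with $\mu(B_r(x))\le\int_{B_r(x)}f$. By differentiation of measures, $\mu\le f\,dx$.

Lemma 2.1 now shows that $\mu$ has a bounded density, so $\Lambda\in C^1$. By (6.1), every point of $\operatorname{supp}\mu$ is a minimum point of $\Lambda$. Thus $\mu$ is a steady state, and Theorem 1 is proved. ∎

## 7. Convergence: proof of Theorem 2

Let $\rho(t)$ be a solution, with $v=-\nabla K*\rho$ and $f=F*\rho$. On bounded time intervals, $v$ is locally log-Lipschitz and in $W^{1,p}_{\rm loc}$, and $\operatorname{div}v=\rho-f$ is locally bounded. By standard transport theory [DL], $\rho(t)$ is the push-forward of $\rho(0)$ by the flow of $v$, and along almost every trajectory
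$$\dot\rho=\rho(f-\rho). \tag{7.1}$$
Differentiating $E$ along the flow gives
$$E[\rho(t)]+\int_0^t\!\!\int|v|^2\rho=E[\rho(0)]. \tag{7.2}$$

### Proof of (c)

Suppose (E) holds and the supports have diameter less than $D$. Enlarge $D$ so that $D>2R$ and $m(D)>1$. We can change $F$ on $(D,\infty)$ to make $K$ tame, without changing the solution or $\rho_*$. So it suffices to treat tame $K$ and a family that is tight modulo isometries.

*Uniform bounds.* Splitting $F$ as in Lemma 2.1 gives $f\le\frac12\|\rho\|_\infty+C$. By (7.1),
$$\|\rho(t)\|_\infty\le\max(\|\rho(0)\|_\infty,2C)\qquad\text{for all }t.$$
Thus $v$ and $f$ are uniformly bounded.

Each of the kernels $F$ and $\nabla K$ is the sum of a bounded continuous kernel and one of arbitrarily small $L^1$ norm. So narrow convergence of uniformly bounded densities implies locally uniform convergence of the corresponding $v$ and $f$.

*Weak limits.* Let $t_k\to\infty$. After applying isometries and passing to a subsequence, $\rho(t_k)$ converges narrowly to a bounded probability density $\rho_\infty$. Fix $T>0$. Since $E$ is bounded below, (7.2) gives
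$$\varepsilon_k:=\int_{t_k-T}^{t_k}\int|v|^2\rho\longrightarrow0 .$$

The length of a trajectory over $[t_k-T,t_k]$ has mean square at most $T\varepsilon_k$ with respect to mass. Therefore $\rho(t_k-s)\to\rho_\infty$ narrowly, uniformly for $s\in[0,T]$. The fields $v$ and $f$ converge locally uniformly to those of $\rho_\infty$, again uniformly in $s$. It follows that
$$T\int|\nabla K*\rho_\infty|^2\rho_\infty=\lim\varepsilon_k=0 .$$
So $\rho_\infty$ is a steady state. By Theorem 1 we may take $\rho_\infty=\rho_*=1_{B_R}f_*$, where $f_*=F*\rho_*$.

*Strong convergence.* Fix $\delta>0$. Apart from a set of mass $o(1)$, each trajectory is at some $x\in B_R$ at time $t_k$ and satisfies $f\le\alpha:=f_*(x)+\delta$ throughout $[t_k-T,t_k]$.

On such a trajectory, (7.1) gives $\dot\rho\le-(\rho-\alpha)^2$ whenever $\rho>\alpha$. Hence $\rho(t_k,x)\le\alpha+1/T$, and
$$\limsup_k\int(\rho(t_k)-\rho_*)^+\le(\delta+1/T)\,|B_R| .$$
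Let $\delta\to0$ and $T\to\infty$. Both densities have mass one, so $\rho(t_k)\to\rho_*$ in $L^1$. This proves (1.3).

### Proof of (b)

By (7.2) and (6.2), the solution is tight modulo isometries. Apply (c).

### Proof of (a)

The centre of mass is conserved; take it to be $0$. The supports are uniformly bounded, as shown in [FHK, FH]. We recall the argument.

Let $R_T$ be the largest value of $|x|$ on the supports during $[0,T]$. The density estimate in the proof of (c), applied on the supports, gives
$$\|\rho(t)\|_\infty\le C(1+R_T)^{(q-2)^+}\qquad(0\le t\le T),$$
with $C$ independent of $T$. A bound of the same form follows for $|\nabla G*\rho|$.

If $R_T$ exceeds the initial radius, it is attained at a positive time, at a point $x$ with $v\cdot x\ge0$. The quantity $s(y)=(x-y)\cdot x/|x|$ has $\rho$-mean $R_T$ and satisfies $0\le s\le|x-y|\le2R_T$ on the support. So the inward attraction at $x$ satisfies
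$$\int|x-y|^{q-2}s(y)\rho(y)\,dy\ \ge\ \min(1,2^{q-2})\,R_T^{q-1}.$$
For $q\ge2$ this follows from Jensen's inequality, and for $q<2$ from $|x-y|\le2R_T$. Thus
$$R_T^{q-1}\le C(1+R_T)^{(q-2)^+},$$
which bounds $R_T$ independently of $T$, since $q>1$.

Part (c) now applies. Because the supports are bounded and the centre of mass is $0$, the only possible limit is $\rho_*$ centred at $0$. ∎
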